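\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
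\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Gdiv}{\Gamma_{\mathrm{div}}}

\title{Specializations of Mordell--Weil groups in abelian schemes and $p$-adic periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an abelian scheme of relative dimension $g$ with symplectic monodromy over a curve defined over $\bar\Q$, a finitely generated group $\Gamma$ of sections, and a subvariety $V$ of the generic fiber of codimension at least $2$. Assume that $V$ misses the division group of $\Gamma$. We show that the number of parameters at which an element of $\Gamma$ specializes into $V$ is bounded independently of that element. If the rank of $\Gamma$ is smaller than the codimension of $V$, for example if $\Gamma$ is cyclic, there are only finitely many such parameters altogether. When $V$ meets the division group, the same holds outside a bounded number of congruence classes modulo any large prime.

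These are analogues, for non-isotrivial abelian schemes, of theorems of Ailon--Rudnick and Amoroso--Masser--Zannier. They follow from relations that Frobenius imposes on $p$-adic logarithms, whose non-triviality we derive from monodromy.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

\subsubsection*{Specialization theorems}

Let $\cA\to S$ be an abelian scheme without isotrivial part over a curve defined over $\bar\Q$, and let $\Gamma$ be a finitely generated group of sections. By a theorem of J.~Silverman \cite{Sil83}, the parameters at which some non-zero element of $\Gamma$ vanishes have bounded height. For tori much more is known. F.~Amoroso, D.~Masser, and U.~Zannier \cite{AMZ} proved that the origin can be replaced by an arbitrary subvariety, provided that $\Gamma$ is constant-free. This leads to the following problem.

\begin{question}
Let $\cV\subset\cA$ be a closed subvariety. Consider the $t\in S(\bar\Q)$ for which $\gamma(t)\in\cV$ for some $\gamma\in\Gamma$ not contained in $\cV$. Do they have bounded height? Are they finite in number when $\cV$ has codimension at least $2$?
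\end{question}

The second part is a problem of unlikely intersections. Our simplest result is the following.

\begin{theorem}\label{cyclic}
Let $\cA\to S$ be an abelian scheme of relative dimension $g$ over a smooth irreducible curve over $\bar\Q$, with monodromy Zariski dense in $\Sp_{2g}$, and let $P$ be a section. Let $V$ be a closed subvariety of the generic fiber, of codimension at least $2$, with closure $\cV$ in $\cA$. Assume that no geometric point of $V$ has a positive multiple in $\Z P$.

Then the set $\{t\in S(\C): nP(t)\in\cV\text{ for some }n\in\Z\}$ is finite.
\end{theorem}

The condition on the codimension cannot be weakened, see Section~\ref{examples}.

\subsubsection*{Greatest common divisors}

The divisor $\gamma^*\cV$ on $S$ is the greatest common divisor of the equations of $\cV$ evaluated at $\gamma$. N.~Ailon and Z.~Rudnick \cite{AR} showed that, for multiplicatively independent non-constant polynomials $a,b\in\C[t]$, all the $\gcd(a^n-1,b^n-1)$ divide one fixed polynomial. Elliptic analogues were proposed in \cite{Sil04}. In those problems $\cV$ is a subgroup scheme, so that Silverman's theorem bounds the height of the parameters from the start. For a general $\cV$ in a non-isotrivial family no such bound is available, and our argument works without one.

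\subsection{Our main results}

\textbf{Our setting:} Let $K\subset\C$ be a number field and $S$ a smooth geometrically irreducible curve over $K$, with function field $F$. Let $\cA\to S$ be an abelian scheme of relative dimension $g\geq2$ with generic fiber $A$. We assume throughout that its monodromy is Zariski dense in $\Sp_{2g}$. Let $\Gamma\subset\cA(S)$ be a finitely generated group of rank $r\geq1$, and put
\[
\Gdiv:=\{Q\in A(\bar F): mQ\in\Gamma\text{ for some }m\geq1\}.
\]
Let $V\subsetneq A$ be a closed subvariety, possibly reducible, and let $\cV$ be its closure.

The abelian variety $A$ is geometrically simple. Hence, by the Mordell--Lang theorem \cite{Fal,McQ}, the set $V(\bar F)\cap\Gdiv$ is finite.

\begin{definition}
1. The elements of $V(\bar F)\cap\Gdiv$ are called the \textbf{generic solutions}.

2. A point $t\in S(\bar\Q)$ is called \textbf{exceptional} if $\gamma(t)\in\cV$ for some $\gamma\in\Gamma\setminus V(F)$.

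3. For a prime $p$ we write $\Gamma^{(p)}$ for the set of $\gamma\in\Gamma$ such that, for every generic solution $Q$, the image of $\gamma-Q$ in $\Gamma\otimes\Q$ lies outside $p(\Gamma\otimes\Z_{(p)})$.
\end{definition}

Thus $\Gamma^{(p)}$ omits a bounded number of classes modulo $p\Gamma$. If there is no generic solution then $\Gamma^{(p)}=\Gamma$.

\begin{theorem}\label{main}
Assume that $\dim V\leq g-2$. For every sufficiently large prime $p$ the following hold.
\begin{enumerate}
\item There is a constant $C_p$ with $\deg\gamma^*\cV\leq C_p$ for all $\gamma\in\Gamma^{(p)}$. In particular, the exceptional points that come from $\Gamma^{(p)}$ have bounded degree over $K$.
\item If $r+\dim V<g$, there is an effective divisor $D_p$ on $S$ with $\gamma^*\cV\leq D_p$ for all $\gamma\in\Gamma^{(p)}$.
\end{enumerate}
\end{theorem}

The condition on $\gamma$ can be traded for a local condition on $t$.

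\begin{theorem}\label{local}
Assume that $r+\dim V<g$ and let $e\geq1$. For every sufficiently large prime $p$, only finitely many exceptional points $t$ are such that $K(t)$ has a place above $p$ with ramification index at most $e$. In particular, there are only finitely many exceptional points of any given degree.
\end{theorem}

\begin{remark}
We answer the Question completely when $r+\dim V<g$ and there is no generic solution. We do not answer it in general. For hypersurfaces we only bound multiplicities, and when $r+\dim V\geq g$ we do not obtain finiteness. If generic solutions exist, we do not exclude an infinite sequence of exceptional points whose sections are congruent to a generic solution modulo more and more primes.
\end{remark}

\subsection{Applications to families of curves}

Taking for $V$ a curve in its Jacobian, we get a form of Chabauty's theorem that is uniform in a pencil.

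\begin{cor}\label{curves}
Let $\mathcal C\to S$ be a family of smooth projective curves of genus $g\geq3$, with monodromy Zariski dense in $\Sp_{2g}$, embedded in its Jacobian by means of a section. Let $\Gamma$ be a finitely generated group of sections of the Jacobian, of rank at most $g-2$, and let $d\geq1$.

Then, for all but finitely many $t\in S(\bar\Q)$ of degree at most $d$, every point of $\mathcal C_t$ in the specialization of $\Gamma$ is the value of a section of $\mathcal C$.
\end{cor}

\subsection{A summary of related results}

When $V$ is a point, finiteness follows from the theorem of F.~Barroero and L.~Capuano \cite{BC}, which builds on work of Masser and Zannier such as \cite{MZ}. We use their theorem below. For two curves in a fixed abelian variety, the intersections of one with the multiples of the other are studied by Barroero, G.~Dill, and L.~K\"uhne \cite{BDK}. We know of no earlier result that gives finiteness over $\bar\Q$, or a uniform bound for $\deg\gamma^*\cV$, for a general subvariety of positive dimension in a non-isotrivial family.

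The closest work in method is that of N.~Dogra \cite{Dog}, who combined the Chabauty--Skolem method in families with the Ax--Schanuel theorem. Section~\ref{disc} is an argument of that kind. It deals with one residue disc at a time, whereas points of $S(\bar\Q)$ fill infinitely many discs and can be arbitrarily ramified. Our main task is to control these two phenomena.

The use of Frobenius to confine unramified points to finitely many residue discs goes back to work on the Manin--Mumford conjecture by M.~Raynaud \cite{Ray}, R.~Coleman \cite{Col}, and A.~Buium \cite{Bui96}. See \cite{DP} for a recent application to curves in a fixed abelian variety, and \cite{LV} for the role of the semilinearity of Frobenius in families. A period relation is compared with its Frobenius conjugate in \cite{OAI}, from which we also take the proof of Lemma~\ref{hecke}. The Zariski closures of $\Gamma$ in jet groups used in Section~\ref{contact} come from \cite{Bui92}.

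\subsection{Organization of the paper}

In Sections~\ref{setting} and~\ref{logs} we fix integral models and review logarithms on the universal vector extension. Sections~\ref{pairs} and~\ref{functional} limit the relations that these logarithms can satisfy as functions.

We then work at one large prime. In Section~\ref{contact} we bound the order of contact of $\gamma$ with $\cV$ modulo $p$, which bounds the ramification of exceptional points. In Section~\ref{frobenius} we construct relations along a chain of Frobenius conjugates, and deduce that exceptional points of bounded ramification lie in finitely many residue discs. Section~\ref{disc} treats a single disc. We assemble these pieces in Section~\ref{proofs} and end with some examples.

\part{Background material}

\section{The setting and notational conventions}\label{setting}

Write $\Gamma$ as the direct sum of its torsion subgroup and a free group. It suffices to prove our theorems for the free part and for each of the finitely many translates of $V$ by torsion elements of $\Gamma$. So we assume that $\Gamma$ is free, with basis $P_1,\dots,P_r$. We write $n(Q)\in\Q^r$ for the coordinates in $\Gamma\otimes\Q$ of a point $Q\in\Gdiv$, and we put
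\[
\cN:=\{n(Q):Q\text{ a generic solution}\}.
\]

\subsection{Models}

Let $\bar S$ be the smooth completion of $S$. Choose $M\geq1$ so that, over $\cO:=\cO_K[1/M]$, the following hold:
\begin{enumerate}
\item $\bar S$ has a smooth projective model $\cS$;
\item the N\'eron model of $A$ over $\bar S$ extends to a smooth quasi-projective commutative group scheme $\cG\to\cS$, and the $P_i$ extend to sections of $\cG$;
\item $\cO$ is unramified over $\Z$, and $\cN\subset\Z[1/M]^r$.
\end{enumerate}
We allow ourselves to enlarge $M$. From now on $\cV$ is the closure of $V$ in $\cG$, and $\cQ\subset\cV$ is the closure of the set of generic solutions. Over $K$ their dimensions are $\dim V+1$ and at most $1$, respectively.

For a prime $\fp$ of $\cO$, with residue field $\F_q$ of characteristic $p$, we regard $K_\fp$ as a subfield of $\C_p$. We write $\Fr$ for the $q$-power Frobenius endomorphism of any $\F_q$-scheme. We also fix a $K$-isomorphism of abstract fields $\C_p\simeq\C$. It is used only to transfer statements about formal power series.

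\subsection{Meeting a generic solution}

Let $T_0$ be the set of $t\in S(\bar\Q)$ at which some non-zero element of $\Gamma$ vanishes. It is stable under conjugation over $K$.

\begin{lemma}\label{dependent}
The set $T_0$ is finite. If $t\in S(\bar\Q)$ and $\gamma\in\Gamma\setminus V(F)$ satisfy $\gamma(t)\in\cQ$, then $t\in T_0$.
\end{lemma}

\begin{proof}
Theorem 1.1 of \cite{BC} concerns an irreducible curve in an abelian scheme over a curve, everything being defined over $\bar\Q$. It says that, if the curve lies in no proper subgroup scheme even after a finite base change, then it meets the union of the flat subgroup schemes of codimension at least $2$ in a finite set. The geometric endomorphism ring of $A$ is $\Z$, so this applies to $(P_1,\dots,P_r)$ in $\cA^r$. A non-trivial linear relation defines a flat subgroup scheme of codimension $g\geq2$. Hence $T_0$ is finite.

Let $\gamma(t)$ lie on the closure of a generic solution $Q$, and write $mQ=\gamma'\in\Gamma$. Suppose that $m\gamma=\gamma'$. Then $\gamma$ and the closure of $Q$ are irreducible components of the \'etale $S$-scheme $[m]^{-1}(\gamma')$. They meet, so they coincide, which contradicts $\gamma\notin V(F)$. Therefore $m\gamma-\gamma'$ is non-zero, and it vanishes at $t$.
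\end{proof}

\section{A short review of logarithms in families}\label{logs}

\subsection{The universal vector extension}

We refer to \cite{MM} and \cite{BP} for this material. Choose an affine open $\cS^\circ\subset\cS$, dense in every fiber and with generic fiber $S^\circ\subset S$, over which $\cG$ is an abelian scheme. We still call this abelian scheme $\cA$. Let
\[
0\to U\to E\to\cA\to0
\]
be its universal vector extension. Here $U$ is a vector group of rank $g$, and $\Lie E$ is the de Rham homology of $\cA$, with its Gauss--Manin connection $\nabla$. After shrinking $\cS^\circ$ we fix a frame of $\Lie E$ that extends a frame of $U$. We also fix lifts $\tilde P_i\in E(\cS^\circ)$ of the $P_i$, which exist since $\cS^\circ$ is affine.

In characteristic $0$ the group $E$ has a logarithmic derivative. This is an algebraic and additive operator $\partial$, from sections of $E$ to $1$-forms with values in $\Lie E$, such that
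\[
\partial(\exp v)=\nabla v .
\]
This formula is an identity of formal series along the zero section, so it holds for the $p$-adic exponential as well.

By an \textbf{arc} in a variety we mean a $\C[[z]]$-point. Let $x$ be an arc in $S^\circ$. We write $Y(x)$ for a fundamental matrix of $x^*\nabla$ in our frame.

\begin{definition}
Let $\tilde b$ be an arc in $E$ above $x$, with image $b$ in $\cA$. A \textbf{logarithm} of $\tilde b$ is a section $\lambda$ of $x^*\Lie E$ with $\nabla\lambda=\partial\tilde b$. Its image in $x^*\Lie\cA$ is called an \textbf{abelian logarithm} of $b$.
\end{definition}

Logarithms exist, are additive, and are unique up to horizontal sections. If $u$ is a section of $U$, then $\lambda+u$ is a logarithm of $\tilde b+u$. So the abelian logarithms of $b$ do not depend on the lift.

Suppose that $b$ is convergent, in the complex or the $p$-adic sense, and that $Nb=\exp(Nv)$ for some $N\geq1$. Then $v$ is an abelian logarithm of $b$. Indeed, lift $v$ to a section $\tilde v$ of $\Lie E$. After replacing $N$ by a multiple, $\exp(N\tilde v)$ is defined and lifts $Nb$, and it has the logarithm $N\tilde v$.

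\subsection{\texorpdfstring{$p$}{p}-adic logarithms and Frobenius}

Fix $\fp$ and an integer $e$ with $1\leq e<p-1$. Choose $\varpi\in\C_p$ with $\varpi^e=p$.

Every point of $E(\cO_{\C_p})$ has positive multiples arbitrarily close to the origin of its fiber. Hence the formal logarithm extends uniquely to a fiberwise homomorphism $\Log$ on $E(\cO_{\C_p})$. It is locally analytic, and along a convergent arc it is a logarithm in the above sense. It is not rigid analytic, but a suitable combination of its values is.

\begin{prop}\label{crystal}
On the rigid space of pairs $(x,x')\in\cS^\circ(\cO_{\C_p})^2$ with $x'\equiv\Fr(x)\bmod\varpi$ there is a horizontal analytic linear map
\[
\Phi(x,x'):\Lie E_x\to\Lie E_{x'}
\]
with the following property. Consider the pairs $(\tilde y,\tilde y')\in E(\cO_{\C_p})^2$ whose images in $\cA$ satisfy $y'\equiv\Fr(y)\bmod\varpi$, and let $x,x'$ be their base points. On this quasi-compact rigid space the function
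\[
\Psi(\tilde y,\tilde y'):=\Log\tilde y'-\Phi(x,x')\Log\tilde y
\]
is rigid analytic.
\end{prop}

\begin{proof}
We use the crystalline nature of the universal extension \cite[Chapter II]{MM}. Let $R$ be a ring in which $p$ is nilpotent and $I\subset R$ an ideal with nilpotent divided powers. A homomorphism between the reductions modulo $I$ of two abelian schemes over $R$ induces canonically a homomorphism of their universal extensions over $R$. It lifts the natural one modulo $I$ and commutes with base change. On Lie algebras it is the map induced on crystalline homology, which is horizontal.

The space of pairs $(x,x')$ is the generic fiber of a flat affine $p$-adic formal scheme $\operatorname{Spf}R$, on which $x'=\Fr\circ x$ modulo $\varpi$. Thus $\Fr$ gives a homomorphism $\cA_x\to\cA_{x'}$ over $R/\varpi$. Since $e<p-1$, the ideal $\varpi R$ has divided powers that are nilpotent modulo every $p^k$. Passing to the limit over $k$, we get a homomorphism $f:E_x\to E_{x'}$ of $p$-adic formal group schemes. Put $\Phi:=\Lie f$. Then
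\[
\Psi(\tilde y,\tilde y')=\Log\bigl(\tilde y'-f(\tilde y)\bigr).
\]
The image $w$ of $\tilde y'-f(\tilde y)$ in $\cA$ is congruent to $0$ modulo $\varpi$. Choose a section $s$ of $E\to\cA$ over the formal completion of $\cA$ along its origin, with $s(0)=0$. Then $\tilde y'-f(\tilde y)=s(w)+u$, where $u$ is an analytic function with values in $U$. So $\Psi=\Log s(w)+u$. The first term is given by a power series in $w$ that converges on the closed polydisc of radius $|\varpi|$.
\end{proof}

\part{Determining the functional relations}

\section{Isogenous pairs}\label{pairs}

We will work with several points of $S$ at once. Their periods are independent away from the following curve.

\begin{lemma}\label{hecke}
Only finitely many irreducible curves $T\subset S_\C\times S_\C$ dominate both factors and are such that the two pullbacks of $\cA$ are isogenous over the geometric generic point of $T$.
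\end{lemma}

\begin{proof}
We follow the argument given for $g=2$ in \cite{OAI}. After a finite base change and an isogeny, we may assume that $\cA$ has a principal polarization and a level $3$ structure. Let $C$ be the closure of the image of $S$ in the moduli space, and let $X$ be an irreducible component of its preimage in Siegel space. Write $\Delta$ for the stabilizer of $X$ in the principal congruence subgroup of level $3$, and $H$ for its stabilizer in $\Sp_{2g}(\R)$.

The group $H$ is closed. Its Lie algebra is normalized by $\Delta$, which is Zariski dense, so it is $0$ or $\mathfrak{sp}_{2g}(\R)$. The latter is impossible, since $X$ is a curve and $g\geq2$. Hence $H$ is discrete and acts properly on $X$. The quotient $\Delta\backslash X$ has finite area for the invariant metric, by the Schwarz lemma at the punctures of $C$. It follows that $[H:\Delta]<\infty$.

Let $T$ be as in the statement. The generic endomorphism ring is $\Z$, so the isogeny multiplies the polarization by a positive rational number. Locally on $T$, choose the period points of both factors in $X$. They are then related by a fixed element of $\GSp_{2g}(\Q)^+$. This element preserves $X$, so it acts as an element of $H$.

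The preimage in $X$ of a general point $c\in C$ is a single $\Delta$-orbit. Therefore all the curves $T$ together relate $c$ to at most $[H:\Delta]$ points of $C$. As $S\to C$ has finite degree, there are finitely many $T$.
\end{proof}

The set of these curves is stable under $\operatorname{Aut}(\C/K)$, so their union is defined over $K$. We write $\cH$ for its closure in $\cS\times_\cO\cS$.

\section{Functional relations}\label{functional}

We need two known results.

\medskip
\noindent\textbf{The Ax--Schanuel theorem} \cite[Theorem 1.1]{BT}, see also \cite{BCFN}. Consider an admissible graded-polarizable variation of integral mixed Hodge structures on a smooth irreducible complex variety $W$, with algebraic monodromy group $G$. Let $\Sigma$ be a horizontal leaf in the algebraic bundle of frames. Its Zariski closure $\Omega$ has fibers of dimension $\dim G$ over $W$. Let $Z\subset\Omega$ be an algebraic subvariety and $Z'$ an irreducible component of $Z\cap\Sigma$ whose image in $W$ is Zariski dense. Then $\dim Z\geq\dim Z'+\dim G$.

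\medskip
\noindent\textbf{Monodromy of logarithms} \cite[Proposition 1 and Theorem 3]{And}. Let $B\to W$ be an abelian scheme of relative dimension $h$ without isotrivial factor, with algebraic monodromy group $G_0$. Let $b$ be a section whose multiples are Zariski dense in the generic fiber. Then the algebraic monodromy group $G$ of the variation attached to the $1$-motive $[\Z\to B]$, $1\mapsto b$, has dimension $\dim G_0+2h$.

\begin{prop}\label{independence}
Let $x_0,\dots,x_m$ be non-constant arcs in $S^\circ$ such that no pair $(x_i,x_j)$ with $i<j$ lies in $\cH$. For each $j$ let $b_{j1},\dots,b_{jk}$ be $\Z$-linearly independent arcs in $\cA$ above $x_j$. Let $L\subset\C((z))$ be the field generated over $\C$ by the coordinates of all the $b_{ji}$. Choose arcs $\tilde b_{ji}$ in $E$ that lift them and are defined over $L$, with logarithms $\lambda_{ji}$.

Put $L':=L(Y(x_0),\dots,Y(x_m))$. Then
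\[
\trdeg_\C L+\trdeg_{L'}L'\bigl((\lambda_{ji})_{j,i}\bigr)\geq2gk(m+1)+1 .
\]
\end{prop}

\begin{proof}
Let $W$ be a resolution of the Zariski closure of the tuple $(\tilde b_{ji})$. Its function field is $L$, and the tuple lifts to a Zariski dense arc $\varphi$ in $W$. Over $W$ consider $B:=\prod_j(x_j^*\cA)^k$ with the section $b:=(b_{ji})$.

The geometric generic fibers of the $x_j^*\cA$ are simple and non-isotrivial, with endomorphism ring $\Z$. They are pairwise non-isogenous. If $(x_i,x_j)$ is dense in $S\times S$, this holds because the fibers of $\cA$ are not all isogenous. Otherwise it holds by the definition of $\cH$. So the multiples of $b$ are Zariski dense, and
\[
\dim G=\dim G_0+2gk(m+1).
\]

The chosen lifts identify the de Rham bundle of the $1$-motive with the sum of $\bigoplus_j(x_j^*\Lie E)^k$ and $\cO_W$. Along $\varphi$, its horizontal sections are spanned by those of the first summand and by $((\lambda_{ji}),1)$. So $\varphi$ lifts to a formal arc in a leaf $\Sigma$, and the Zariski closure $Z$ of this lift has function field $L'((\lambda_{ji}))$. The lift lies in the formal completion of some irreducible component $Z'$ of $Z\cap\Sigma$. This component has positive dimension and Zariski dense image in $W$. Therefore
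\[
\trdeg_\C L'((\lambda_{ji}))\geq\dim G+1.
\]
The description of $\Omega$ for the variation attached to $B$ gives $\trdeg_LL'\leq\dim G_0$. The result follows by subtraction.
\end{proof}

\subsubsection*{Application to the case of interest}

Let $y$ be an arc in $\cV$ above a non-constant arc $x$ in $S^\circ$. The $P_i(x)$ are linearly independent, because $x$ embeds $F$ in $\C((z))$. A linear relation among $y,P_1(x),\dots,P_r(x)$ would thus exhibit $y$ as a generic solution. Hence
\begin{equation}\label{indep}
y,P_1(x),\dots,P_r(x)\text{ are linearly independent unless $y$ lies in }\cQ .
\end{equation}

\begin{cor}\label{single}
Let $x$ and $y$ be as above, and let $\ell_i$ be an abelian logarithm of $P_i(x)$. Write $L_0:=\C(x,Y(x))$.
\begin{enumerate}
\item The $gr$ coordinates of $\ell_1,\dots,\ell_r$ are algebraically independent over $L_0$.
\item If $y$ does not lie in $\cQ$, the coordinates of any abelian logarithm of $y$ have transcendence degree at least $g-\dim V$ over $L_0(\ell_1,\dots,\ell_r)$.
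\end{enumerate}
\end{cor}

\begin{proof}
Apply Proposition~\ref{independence} with $m=0$ to the $P_i(x)$. Here $\trdeg L=1$, so all $2gr$ coordinates of their logarithms are independent over $L_0$. This gives (1).

For (2) we add $y$ to the list, and lift it by a local algebraic section of $E\to\cA$. Let $\delta$ be the transcendence degree in question. Now $\trdeg L\leq\dim V+1$, and the logarithms contribute at most $2gr+g+\delta$. So $\dim V+1+2gr+g+\delta\geq2g(r+1)+1$.
\end{proof}

\part{Constructing relations at a finite place}

\section{Orders of contact}\label{contact}

In this section $V$ is allowed to be a hypersurface.

\begin{prop}\label{multiplicity}
There is an integer $B\geq1$ such that, for all but finitely many $\fp$ and all $\gamma\in\Gamma^{(p)}$, the closed subscheme $\gamma^{-1}(\cV)\otimes\bar\F_q$ of $\cS\otimes\bar\F_q$ has length at most $B$ at every point.
\end{prop}

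For $k\geq0$ let $J_k\to\cS$ be the scheme of $k$-jets of sections of $\cG$. It is the Weil restriction of $\cG$ from the $k$-th infinitesimal neighborhood of the diagonal in $\cS\times_\cO\cS$. It is a smooth commutative group scheme of finite type, and the jets that lie in $\cV$ form a closed subscheme $J_k\cV$. We write $j_k\gamma$ for the jet of a section $\gamma$.

\begin{lemma}\label{jets}
Let $s\in\bar S(\C)$. For $k$ large enough, every point $(w,\nu)$ of the Zariski closure of
\[
\{(j_k\gamma(s),n(\gamma)):\gamma\in\Gamma\}\subset J_{k,s}\times\mathbb G_a^r
\]
with $w\in J_k\cV$ satisfies $\nu\in\cN$.
\end{lemma}

\begin{proof}
\textbf{Step 1: Algebraic subgroups.} Let $G$ be a connected commutative complex algebraic group. Every subspace of $\Lie G$ that contains the periods is the Lie algebra of an algebraic subgroup. Indeed, an invariant $1$-form without periods is exact in algebraic de Rham cohomology. It is thus the differential of a regular function that vanishes at $0$, and this function is a homomorphism $G\to\mathbb G_a$.

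Near $s$ the relative exponential $\Lie\cG\to\cG$ is a local biholomorphism. So each period of $\cG_s$ extends uniquely to a holomorphic germ $\lambda$ with $\exp\lambda=0$, and the periods of $J_{k,s}$ are the jets of these germs. Let $\Lambda$ be their complex span. Choose $c\geq1$ so that every $cP_i(s)$ is in the identity component of $\cG_s$, and choose germs $\ell_i$ with $\exp(c\ell_i)=cP_i$. Put
\[
\mathfrak h:=(\Lambda\times0)+\sum_{i=1}^r\C\cdot(\ell_i,n(P_i)).
\]
This is a finite-dimensional space of pairs, each made of a germ and a vector.

By the first paragraph, $\exp(j_k\mathfrak h)$ is an algebraic subgroup of $J_{k,s}\times\mathbb G_a^r$. It contains the image of $c\Gamma$. So its sum $H_k$ with the image of $\Gamma$ is an algebraic subgroup as well, and $H_k$ contains the Zariski closure in the statement.

\textbf{Step 2: Passing to the limit.} The maps $H_{k+1}\to H_k$ are surjective. Their kernels are algebraic subgroups of vector groups, hence connected. Since $\dim H_k\leq\dim\mathfrak h$, these maps are isomorphisms for large $k$. Under them the closed subsets
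\[
Z_k:=H_k\cap(J_k\cV\times\mathbb G_a^r)
\]
form a decreasing sequence, which stabilizes. Take $k$ in the stable range and $(w,\nu)\in Z_k$. Then $w$ is the jet of a holomorphic germ
\[
y=\gamma_0+\exp\Bigl(\lambda+\sum_ia_i\ell_i\Bigr),\qquad\nu=n(\gamma_0)+(a_1,\dots,a_r),
\]
with $\gamma_0\in\Gamma$, $\lambda\in\Lambda$, $a_i\in\C$, and all jets of $y$ lie in $\cV$. Hence $y$ lies in $\cV$.

\textbf{Step 3: Identifying the germ.} Expand $y$ at a nearby point of $S^\circ$. There $\ell_i$ is an abelian logarithm of $P_i$, and $\lambda$ is the image of a horizontal section of $\Lie E$. So $\sum\nu_i\ell_i$ is an abelian logarithm of $y$. Since $g-\dim V\geq1$, Corollary~\ref{single}(2) shows that $y$ is a branch of a generic solution $Q$.

Then $\sum n_i(Q)\ell_i$ is another abelian logarithm of $y$. Hence the coordinates of $\sum(\nu_i-n_i(Q))\ell_i$ lie in $L_0$. Corollary~\ref{single}(1) gives $\nu=n(Q)$.
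\end{proof}

\begin{proof}[Proof of Proposition~\ref{multiplicity}]
Let $\xi$ be the generic point or a closed point of $\bar S$, and let $T$ be its closure in $\cS$. A $K$-embedding of its residue field in $\C$ gives a point $s\in\bar S(\C)$. Let $k=k(\xi)$ be given by Lemma~\ref{jets}.

In $(J_k\times\mathbb A^r)|_T$ take the closure of the points $(j_k\gamma(\xi),n(\gamma))$. It contains the restriction to $T$ of every section $(j_k\gamma,n(\gamma))$. Intersect it with $J_k\cV\times\mathbb A^r$, and remove the part that lies over the closure of $\cN$ in $\mathbb A^r_\cO$. The Zariski closure of a set of rational points commutes with field extension. So, by the lemma, the resulting locally closed set has empty fiber over $\xi$. By Chevalley's theorem its fibers are empty over a dense open subset $T'$ of $T$.

Thus, at a geometric point of $T'$ of characteristic $p$, the $k$-jet of a section $\gamma\in\Gamma^{(p)}$ does not lie in $\cV$. In other words, the length in question is at most $k$ at that point.

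Apply this first to the generic point. Apart from finitely many fibers of $\cS$, the complement of $T'$ is the closure of finitely many closed points of $\bar S$. Apply it then to each of these points, and let $B$ be the largest $k$ that has occurred.
\end{proof}

\begin{cor}\label{ramification}
For $\fp$ and $\gamma$ as in Proposition~\ref{multiplicity}, every residue disc of $\bar S(\C_p)$ contains at most $B$ points of $\gamma^{-1}(\cV)$, counted with multiplicity. Each of these points has ramification index at most $B$ over $K_\fp$.
\end{cor}

\begin{proof}
Over the strict henselization of $\cO$ at $\fp$, the scheme $\gamma^{-1}(\cV)$ is proper with finite special fiber. So it is finite, and is a disjoint union of local schemes, one for each residue disc that it meets. By Nakayama's lemma the generic fiber of each has degree at most $B$.
\end{proof}

\section{Relations among Frobenius conjugates}\label{frobenius}

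For $e\geq1$ let $\mathcal E(\fp,e)$ be the set of exceptional points in $S(\bar K_\fp)$ with ramification index at most $e$ over $K_\fp$. We place no condition on their residue degree.

\begin{prop}\label{residues}
Assume that $\dim V\leq g-2$ and let $e\geq1$. For all but finitely many $\fp$, the image of $\mathcal E(\fp,e)$ in $\cS(\bar\F_q)$ is finite.
\end{prop}

\begin{proof}
Take $p$ larger than $e+1$ and than the degrees of the two projections of $\cH$. The graph of $\Fr^k$ has degree $q^k$ over the second factor. So for $k\geq1$ it is not a component of the reduction of $\cH$, and it meets this reduction in a finite set. Only finitely many points of $\cS(\bar\F_q)$ lie outside $\cS^\circ$, and we may ignore them.

\medskip
\textbf{Step 1: Construction of the relations.} Put $m:=2g+r$. Consider the tuples
\[
(\tilde y_0,\dots,\tilde y_m,\nu)\in E(\cO_{\C_p})^{m+1}\times\cO_{\C_p}^r
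\]
whose images $y_j$ in $\cA$ lie in $\cV$ and satisfy $y_{j+1}\equiv\Fr(y_j)\bmod\varpi$. They are the points of a quasi-compact rigid space over $\C_p$. Let $x_j$ be the base point of $y_j$. The $P_i$ are defined over $\cO$, so $P_i(x_{j+1})\equiv\Fr(P_i(x_j))\bmod\varpi$. By Proposition~\ref{crystal}, the equations
\begin{equation}\label{relations}
\Psi(\tilde y_j,\tilde y_{j+1})=\sum_{i=1}^r\nu_i\,\Psi\bigl(\tilde P_i(x_j),\tilde P_i(x_{j+1})\bigr),\qquad0\leq j<m,
\end{equation}
define a closed analytic subset $\mathcal Z$. It is quasi-compact, so it has finitely many irreducible components \cite{Con}. Note that $\mathcal Z$ does not depend on any choice of $\gamma$.

Let $t\in\mathcal E(\fp,e)$ reduce into $\cS^\circ$, and let $\gamma\in\Gamma\setminus V(F)$ satisfy $\gamma(t)\in\cV$. Choose $\sigma\in\operatorname{Gal}(\bar K_\fp/K_\fp)$ inducing the $q$-th power map on the residue field. The point $t$ is congruent modulo $\varpi$ to an unramified point, and so is each of its conjugates. Hence $\sigma^{j+1}t\equiv\Fr(\sigma^jt)\bmod\varpi$. Put
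\begin{equation}\label{point}
x_j:=\sigma^jt,\qquad\nu:=n(\gamma),\qquad\tilde y_j:=\sum_i\nu_i\tilde P_i(x_j).
\end{equation}
Then $y_j=\gamma(x_j)=\sigma^j(\gamma(t))$ lies in $\cV$, and \eqref{relations} holds because $\Psi$ is additive. So \eqref{point} is a point of $\mathcal Z$.

\medskip
\textbf{Step 2: Non-triviality of the relations.}

\begin{claim}
Let $Z$ be an irreducible component of $\mathcal Z$ on which the reduction of $x_0$ takes infinitely many values. Then there is an index $j$ such that $y_j\in\cQ$ on all of $Z$.
\end{claim}

Suppose not. The reduction of $x_j$ is $\Fr^j$ of the reduction of $x_0$. So every $x_j$ is non-constant on $Z$. For the same reason, and by our choice of $p$, no pair $(x_i,x_j)$ with $i<j$ maps $Z$ into $\cH$.

We can therefore find a smooth point of $Z$ at which no $dx_j$ vanishes, no such pair is in $\cH$, and no $y_j$ is in $\cQ$. Choose a small analytic disc in $Z$ through this point on which every $x_j$ is non-constant, and regard it as an arc. By \eqref{indep}, Proposition~\ref{independence} applies, with $k=r+1$, to the arcs $y_j,P_1(x_j),\dots,P_r(x_j)$. Its field $L$ is generated by the coordinates of the $y_j$, so
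\begin{equation}\label{base}
\trdeg_\C L\leq(m+1)(\dim V+1)\leq(m+1)(g-1).
\end{equation}

We lift $P_i(x_j)$ to $\tilde P_i(x_j)$. We lift $y_j$ by means of a local algebraic section of $E\to\cA$. This lift is $\tilde y_j+u_j$ for some arc $u_j$ in $U$, and it has the logarithm $\Log\tilde y_j+u_j$. Put
\[
\xi_j:=\Log\tilde y_j-\sum_i\nu_i\Log\tilde P_i(x_j).
\]
The relations \eqref{relations} say that $\xi_{j+1}=\Phi(x_j,x_{j+1})\xi_j$. Since $\Phi$ is horizontal, along our arc we have
\[
\Phi(x_j,x_{j+1})=Y(x_{j+1})\,C_j\,Y(x_j)^{-1}
\]
for a constant matrix $C_j$. So all the $\xi_j$ are defined over $L'(\xi_0)$.

It follows that all our logarithms lie in the field generated over $L'$ by the coordinates of the $\Log\tilde P_i(x_j)$, the $u_j$, $\nu$, and $\xi_0$. These are
\[
2gr(m+1)+g(m+1)+r+2g
\]
elements. Proposition~\ref{independence} and \eqref{base} now give
\[
(m+1)(2gr+2g-1)+r+2g\geq(m+1)(2gr+2g)+1 .
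\]
That is, $r+2g\geq m+2$. This contradicts the choice of $m$ and proves the claim.

\medskip
\textbf{Step 3: Conclusion.} Let $Z$ be a component that contains the point \eqref{point}. If the reduction of $x_0$ takes finitely many values on $Z$, the reduction of $t$ is one of them. Otherwise $\gamma(\sigma^jt)\in\cQ$ for some $j$, and Lemma~\ref{dependent} gives $t\in T_0$. There are finitely many components, and $T_0$ is finite.
\end{proof}

\begin{remark}
Each additional conjugate brings $2g$ equations and at most $g+\dim V+1$ unknowns. The $r$ coefficients of $\gamma$ are shared by all conjugates. This is why the rank of $\Gamma$ is unrestricted here, while codimension $2$ is needed.
\end{remark}

\section{Relations on a single residue disc}\label{disc}

The next statement includes the discs that contain points of $\bar S\setminus S$.

\begin{prop}\label{chabauty}
Assume that $r+\dim V<g$ and $e<p-1$. Then every residue disc contains only finitely many points of $\mathcal E(\fp,e)$.
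\end{prop}

\begin{proof}
Let $\bar t\in\cS(\bar\F_q)$. The completed local ring of $\cS$ at $\bar t$ has the form $R[[\tau]]$, where $R$ is finite and unramified over $\Z_p$. The points of $\mathcal E(\fp,e)$ that reduce to $\bar t$ lie in the closed disc $D$ given by $|\tau|\leq|\varpi|$.

The sections that vanish at $\bar t$ form a subgroup $\Gamma_1$ of finite index in $\Gamma$, since $\bar t$ is defined over a finite field. Let $\gamma_1,\dots,\gamma_r$ be a basis of $\Gamma_1$. It suffices to treat the sections in one coset $\gamma_0+\Gamma_1$.

For $i\geq1$, the coordinates of $\gamma_i$ in the formal group of $\cG$ belong to the ideal $(p,\tau)$. On $D$ they are therefore bounded by $|\varpi|<p^{-1/(p-1)}$. On the polydisc of this radius the formal logarithm and exponential are mutually inverse. So $v_i:=\log\gamma_i$ is analytic on $D$, and
\[
y(\tau,\nu):=\gamma_0(\tau)+\exp\Bigl(\sum_{i=1}^r\nu_iv_i(\tau)\Bigr)
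\]
is an analytic map from the affinoid $D\times\{|\nu_i|\leq1\}$ to $\cG$. For $\nu\in\Z^r$ it is the section $\gamma_0+\sum\nu_i\gamma_i$. The set $y^{-1}(\cV)$ has finitely many irreducible components. A component on which $\tau$ is constant accounts for at most one exceptional point.

Let $Z$ be a component on which $\tau$ is not constant, and suppose that $y(Z)\not\subset\cQ$. Choose a small analytic disc in $Z$ on which $\tau$ is non-constant, centered at a point above $S^\circ$ at which $y\notin\cQ$. Along this arc, $y$ has the abelian logarithm $v_0+\sum\nu_iv_i$, where $v_0$ is an abelian logarithm of $\gamma_0$. In the notation of Corollary~\ref{single}, all of $v_0,\dots,v_r$ are defined over $L_0(\ell_1,\dots,\ell_r)$. So this abelian logarithm of $y$ has transcendence degree at most $r$ over that field. Since $r<g-\dim V$, this contradicts Corollary~\ref{single}(2).

Hence $y(Z)\subset\cQ$. By Lemma~\ref{dependent}, the exceptional points that come from $Z$ belong to the finite set $T_0$.
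\end{proof}

\part{The finiteness theorems and applications}

\section{Proofs of the main results}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{local}]
Since $r\geq1$, we have $\dim V\leq g-2$. For $p$ large and every $\fp$ above $p$, the set $\mathcal E(\fp,e)$ is finite by Propositions~\ref{residues} and~\ref{chabauty}. A point as in the theorem has a conjugate over $K$ in one of these finitely many sets. A point of degree at most $e$ over $\Q$ satisfies the local condition at every prime, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $B$ be the integer of Proposition~\ref{multiplicity}. It does not depend on the prime. Take $p>B+1$ so large that, for a prime $\fp$ above $p$, both Corollary~\ref{ramification} and Proposition~\ref{residues} with $e=B$ apply.

Let $\gamma\in\Gamma^{(p)}$. Then $\gamma\notin V(F)$. By Corollary~\ref{ramification}, the divisor $\gamma^*\cV$ on $S$ is supported on $\mathcal E(\fp,B)$ and has degree at most $B$ on each residue disc. By Proposition~\ref{residues}, the set $\mathcal E(\fp,B)$ meets a finite number $N$ of residue discs. So (1) holds with $C_p=BN$. The divisor $\gamma^*\cV$ is defined over $K$, hence $C_p$ also bounds the degrees of its points.

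If $r+\dim V<g$, the set $\mathcal E(\fp,B)$ is finite by Proposition~\ref{chabauty}. Then (2) holds with $D_p$ equal to $B$ times the sum of its points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cyclic}]
The data descend to a number field. No section $nP$ is contained in $\cV$, so each of them meets $\cV$ in finitely many points, all algebraic. This settles the case where $P$ is torsion. Otherwise apply Theorem~\ref{main}(2) to $\Gamma=\Z P$. Here $r+\dim V\leq g-1$ and $\Gamma^{(p)}=\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{curves}]
Let $V$ be the generic curve. The elements of $\Gamma\cap V(F)$ are sections of $\mathcal C$, so the conclusion holds at every point that is not exceptional. If $\Gamma$ is finite there are finitely many exceptional points. Otherwise we apply Theorem~\ref{local}.
\end{proof}

\section{Examples}\label{examples}

\textbf{Case 1: No generic solutions.} This situation is easy to produce. Let $V\subsetneq A$ be arbitrary and take a point $R\in A(\bar F)\setminus\Gdiv$, which becomes a section after a finite base change. The cosets $\Gdiv-kR$, for $k\in\Z$, are disjoint and lie in one group of finite rank. By the Mordell--Lang theorem only finitely many of them meet $V$. So all but finitely many translates $V+kR$ have no generic solution. If $\dim V\leq g-2$, Theorem~\ref{main} applies to these translates with $\Gamma^{(p)}=\Gamma$.

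\medskip
\noindent\textbf{Case 2: Hypersurfaces.} Let $V$ be a divisor without generic solutions. It is ample, as $A$ is simple. By N\'eron's theory, the degree of $\gamma^{-1}(\cV)$ on $\bar S$ differs by a bounded amount from the canonical height of $\gamma$ with respect to $V$. It is therefore unbounded on $\Gamma$. The multiplicities are bounded by Corollary~\ref{ramification}, also at the points of $\bar S\setminus S$. So the number of distinct points of $\gamma^*\cV$ in $S$ is unbounded. Theorems~\ref{cyclic} and~\ref{main} thus fail in codimension $1$.

\medskip
\noindent\textbf{Case 3: A hyperelliptic pencil.} Let $g\geq3$ and consider the curves
\[
\mathcal C_t:\ y^2=x^{2g+1}+x+t^2,
\]
with the marked points $P=(0,t)$ and $\infty$. The polynomial $x^{2g+1}+x$ has simple critical points with distinct critical values. So the monodromy is Zariski dense in $\Sp_{2g}$, see \cite{ACa}. Let $\Gamma$ be generated by $[P-\infty]$, and let $V$ be the locus of classes $[D-(g-2)\infty]$ with $D$ effective of degree $g-2$.

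For $n\geq1$, the section $n[P-\infty]$ specializes into $V$ exactly when the divisor $nP-(n-g+2)\infty$ on $\mathcal C_t$ is linearly equivalent to an effective one. By Theorem~\ref{main} there is a finite set $\cN\subset\Q$ with the following property. For every large prime $p$, only finitely many complex $t$ with $\mathcal C_t$ smooth admit such an equivalence for some $n$ that is not congruent modulo $p$ to an element of $\cN$. By Theorem~\ref{local}, only finitely many such $t$ of bounded degree admit one for any $n$ at all, apart from the $n$ for which it holds identically.

\end{document}
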